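\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Exp}{\mathrm{Exp}}

\begin{document}

\title[Smooth linearization with arbitrary linear part]{On smooth linearization of biholomorphisms with arbitrary linear part at a fixed point}
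\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a formally linearizable germ of biholomorphism of $(\C^n,0)$ whose eigenvalues satisfy a Brjuno condition is $C^\infty$ conjugate to its linear part. Nothing is assumed on the moduli of the eigenvalues, on resonances or on Jordan blocks. In particular, germs with a Jordan block on the unit circle, which in general are not holomorphically linearizable, still have the dynamics of their linear part. For a single non-resonant eigenvalue on the unit circle, the Brjuno condition is optimal. Without any arithmetic assumption, we show that a germ is $C^\infty$ linearizable if and only if it has a formal linearization which converges along the space of bounded orbits. The main theorem also holds for real analytic maps and vector fields.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider a germ $F$ of biholomorphism of $(\C^n,0)$, with linear part $A=DF(0)$ and eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$. A \emph{formal linearization} of $F$ is a formal map $\Phi(z)=z+O(z^2)$ such that
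\begin{equation}\label{conj}
F\circ\Phi=\Phi\circ A .
\end{equation}
It exists as soon as there is no \emph{resonance}, that is, no relation $\lambda^\alpha=\lambda_j$ with $\alpha\in\N^n$, $|\alpha|\ge2$. Two classical theorems turn a formal solution of \eqref{conj} into an actual conjugacy. If $A$ is \emph{hyperbolic}, S.~Sternberg \cite{St58} obtains a $C^\infty$ conjugacy. If $A$ is \emph{semi-simple} and the small divisors $\lambda^\alpha-\lambda_j$ satisfy the Brjuno condition, the work of C.L.~Siegel \cite{Si42}, A.D.~Brjuno \cite{Br71} and H.~R\"ussmann \cite{Ru02} gives a holomorphic one. In dimension one, J.-C.~Yoccoz \cite{Yo95} showed that this condition is optimal. For Gevrey and ultradifferentiable versions of these theorems, see \cite{Sto13,Po17}.

Neither theorem applies when $A$ is neither hyperbolic nor semi-simple. D.~DeLatte and T.~Gramchev \cite{DG02}, then Y.~Mi and L.~Stolovitch \cite{MS22} for blocks of any size, proved holomorphic linearization under small divisor conditions when the spectrum lies in the closed unit disc and the Jordan blocks belong to eigenvalues in its interior. Beyond this case there are obstructions which have nothing to do with arithmetic. If a non-resonant $A$ has a nontrivial Jordan block with eigenvalue of modulus $1$, then the formal linearization diverges for most $F$ (Yoccoz \cite{Yo95}; see also R.~P\'erez-Marco \cite{PM01}, and Yu.~Ilyashenko \cite{Il79} for vector fields). Other divergence phenomena due to Jordan blocks are described in \cite{DG02,YG08}.

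These negative results do not say whether the dynamics of $F$ differs from that of $A$. For an indifferent fixed point in one variable, divergence always has a dynamical meaning, since a topologically linearizable germ is holomorphically linearizable. Our purpose is to show that the divergence caused by Jordan blocks has no such meaning: under a Brjuno condition, formal linearizability implies smooth linearizability for \emph{every} linear part.

Let $E^s,E^c,E^u$ be the sums of the generalized eigenspaces of $A$ for the eigenvalues of modulus $<1$, $=1$, $>1$. The central object is the \emph{space of bounded orbits}
\[
E=\Big\{z:\ \sup_{l\in\Z}|A^lz|<\infty\Big\}\subset E^c .
\]
It is spanned by the eigenvectors of $A$ in $E^c$, so $E\neq E^c$ exactly when there is a nontrivial Jordan block on the unit circle. For $\alpha\in\N^n$ put $|\alpha|_h=\sum_{|\lambda_j|\neq1}\alpha_j$, and set
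\[
\omega_k(m)=\min\Big(\{1\}\cup\big\{|\lambda^\alpha-\lambda_j|:\ \lambda^\alpha\ne\lambda_j,\ |\alpha|\le m,\ |\alpha|_h\le k,\ 1\le j\le n\big\}\Big).
\]

\begin{Definition}
The matrix $A$ satisfies the \emph{neutral Brjuno condition} if
\begin{equation}\label{Br}
\sum_{l\ge0}2^{-l}\log\frac1{\omega_k(2^l)}<\infty\qquad\text{for every }k\in\N .
\end{equation}
\end{Definition}

This condition follows from the usual Brjuno condition. It allows resonances, and it holds automatically when $A$ is hyperbolic. A smooth map is called \emph{flat} along a set if it vanishes there with all its derivatives.

\begin{Theorem}\label{main}
Let $F$ be a germ of biholomorphism of $(\C^n,0)$ whose linear part $A$ satisfies \eqref{Br}. If $F$ is formally linearizable, for instance if there is no resonance, then there is a germ of $C^\infty$ diffeomorphism $h$, tangent to the identity, such that
\[
F\circ h=h\circ A .
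\]
Moreover, $h$ can be chosen so that $\bar\partial h$ is flat along $E\oplus E^s$ and along $E\oplus E^u$.
\end{Theorem}

Thus the orbits of $F$ which stay near the origin form a complex manifold tangent to $E$, on which $F$ acts as a rotation. All other orbits escape as those of $A$ do.

\begin{Remark}
If the powers $A^l$, $l\geq0$, are bounded, then $E\oplus E^s=\C^n$ and $h$ is holomorphic. This is the situation treated in \cite{MS22}. The Diophantine conditions of that paper control all divisors with $|\lambda^\alpha|=|\lambda_j|$, and therefore imply \eqref{Br}. So Theorem \ref{main} contains that result, as well as the Siegel--Brjuno--R\"ussmann theorem for unitary $A$ and Sternberg's theorem for holomorphic germs.
\end{Remark}

The arithmetic condition serves only to verify an exact criterion. Take linear coordinates $z=(x,y)$ with $E=\{y=0\}$. A formal series $\sum_\beta g_\beta(x)y^\beta$ \emph{converges along $E$} if all the $g_\beta$ converge on a common neighborhood of $0$ in $E$. No condition is put on their growth in $\beta$.

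\begin{Theorem}\label{criterion}
A germ of biholomorphism of $(\C^n,0)$ is $C^\infty$ conjugate to its linear part if and only if it has a formal linearization which converges along $E$.
\end{Theorem}

One half of this criterion comes from a version of Sternberg's theorem for arbitrary real matrices. For these, $E$ is defined by the same formula.

\begin{Theorem}\label{flat}
Let $A\in GL_d(\R)$, and let $F$ be a germ of $C^\infty$ diffeomorphism of $(\R^d,0)$ such that $F-A$ is flat along $E$. Then $F\circ h=h\circ A$ for a germ of $C^\infty$ diffeomorphism $h$ such that $h-\id$ is flat along $E$.
\end{Theorem}

For a single eigenvalue we obtain the exact counterpart of the Brjuno--Yoccoz theorem.

\begin{Corollary}\label{sharp}
Let $A\in GL_n(\C)$ have $e^{2\pi i\theta}$, $\theta\in\R\setminus\mathbb Q$, as its only eigenvalue, with any Jordan form. The following are equivalent:
\begin{enumerate}
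\item $\theta$ is a Brjuno number;
\item every germ of biholomorphism with linear part $A$ is $C^\infty$ linearizable;
\item every germ of biholomorphism with linear part $A$ is topologically linearizable.
\end{enumerate}
\end{Corollary}

The conclusion of Theorem \ref{main} cannot be improved to an analytic conjugacy, even for quadratic automorphisms of $\C^2$.

\begin{Corollary}\label{henon}
Let $\lambda=e^{2\pi i\theta}$ with $\theta$ a Brjuno number. The H\'enon map
\[
(x,y)\mapsto(y,\ 2\lambda y-\lambda^2x+y^2)
\]
is $C^\infty$ linearizable at the origin, but not by a holomorphic or real analytic map.
\end{Corollary}

Since resonances are allowed, the theorem applies to real systems, for which an eigenvalue on the unit circle always produces resonances.

\begin{Corollary}\label{real}
A formally linearizable germ of real analytic diffeomorphism of $(\R^n,0)$ whose linear part satisfies \eqref{Br} is $C^\infty$ linearizable. The same holds for a formally linearizable germ of real analytic vector field vanishing at $0$ whose eigenvalues $\ell=(\ell_1,\dots,\ell_n)$ satisfy Brjuno's condition
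\[
\sum_{l\geq0}2^{-l}\log\max\Big(\{1\}\cup\big\{|\langle\alpha,\ell\rangle-\ell_j|^{-1}:\ \langle\alpha,\ell\rangle\neq\ell_j,\ |\alpha|\le2^l,\ 1\le j\le n\big\}\Big)<\infty .
\]
\end{Corollary}

The idea of the proof is as follows. Write $A=Se^N$ with $S$ semi-simple and $N$ nilpotent. On polynomials of degree $m$, the nilpotency order of the derivation $N$ grows with $m$. The inverse of the homological operator then contains unbounded powers of the small divisors, multiplied by factorials, and this is the source of divergence. But $N$ vanishes on $E$. At a fixed order transverse to $E$, only a bounded power of the small divisors occurs, and \eqref{Br} gives convergence along $E$. The remaining error is flat along $E$. An orbit in $E^c$ at distance $\delta$ from $E$ leaves a fixed ball in time $O(1/\delta)$, so this error can be summed along orbits.

Several ingredients come from earlier work. For diagonal $A$, invariant manifolds tangent to eigenspaces were constructed by J.~P\"oschel \cite{Po86}; see \cite{MP26} for recent results on resonant logarithmic vector fields. Section \ref{manifold} combines Brjuno's doubling of degrees with a moving frame as in \cite{Ze77}. Removing flat remainders is a classical technique \cite{St58,Ne69,Ta71,Ro75,Be78,Ch86}. In particular Lemma \ref{hyp}, which gives Theorem \ref{flat} when $E=E^c$, is essentially known, and we prove it for completeness. What we add to this technique is the passage from $E$ to $E^c$, where orbits escape only at a polynomial rate.

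Section \ref{notation} fixes the notations. In Section \ref{manifold} we construct the invariant manifold tangent to $E$, and in Section \ref{along} a linearization converging along $E$. Section \ref{homological} solves the homological equation with flat data, and Section \ref{removal} proves Theorem \ref{flat}. The other results are proved in Section \ref{proofs}.

\section{Notations and preliminaries}\label{notation}

Write $A=Se^N$ with $S$ semi-simple, $N$ nilpotent and $SN=NS$. Then $E=E^c\cap\ker N$. We use linear coordinates $z_1,\dots,z_n$ in which $S=\operatorname{diag}(\lambda_j)$ and $N$ is in Jordan form. Those which do not vanish identically on $E$ are denoted by $x$, and the others by $y$. The restriction $R=A|_E$ is diagonal and unitary. We identify $N$ with the linear vector field $z\mapsto Nz$, and vector fields with derivations.

Let $\Delta_r\subset E$ be the open polydisc of radius $r$, and put
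\[
\cA_r=\cO(\Delta_r)[[y]],\qquad \cA=\bigcup_{r>0}\cA_r\subset\C[[z]] .
\]
Thus $\cA$ is the algebra of series converging along $E$. We denote by $I$ the ideal generated by $y$, by $\fm$ the ideal generated by $z$, and we write $F^*g=g\circ F$.

Let $\cG$ be the set of formal maps tangent to the identity which have components in $\cA$ and $y$-components in $I$. By Taylor's formula, $g\circ\Psi\in\cA$ if $g\in\cA$ and $\Psi\in\cG$. The set $\cG$ is a group. Indeed, an element of $\cG$ is the composition of a biholomorphism preserving $E$ and of a map $\Psi=\id+O(y^2)$. For the latter, $\Psi^*-\id$ maps $I^k$ into $I^{k+1}$, so $\Psi^*$ is inverted on $\cA_r$ by a geometric series.

The Jordan decompositions of $F^*$ on the algebras $\C[[z]]/\fm^k$ define the formal Jordan decomposition $F=F_s\circ\exp X$. Here $F_s$ is semi-simple, and $X$ is a formal vector field with linear part $N$ which commutes with $F_s$. By uniqueness, a formal linearization of $F$ transforms $F_s$ into $S$ and $X$ into $N$.

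\begin{Definition}
We say that $F$ \emph{splits along $E$} if, after a holomorphic change of coordinates tangent to the identity followed by a change of coordinates in $\cG$, we have $F_s=S$ and the components of $X$ belong to $\cA$ and vanish on $E$.
\end{Definition}

We use Borel's theorem in the following form. A formal series in the variables transverse to a linear subspace $L$, with coefficients smooth on a common neighborhood of $0$ in $L$, is the Taylor series along $L$ of a smooth germ.

We also use the theorem of Ehrenpreis and Malgrange \cite{Eh70,Ma62}, \cite[\S7.6]{Ho66}. On a convex open subset of $\R^d$, a linear system $Qu=g$ with constant coefficients and smooth $g$ has a smooth solution if and only if $qg=0$ for every row $q$ of constant coefficient operators such that $qQ=0$.

\begin{Lemma}\label{EM}
Let $P(\partial)$ be a matrix of constant coefficient operators in the $\partial/\partial x_j$, and let $f$ be holomorphic on $\Delta_r$. If $P(\partial)u=f$ has a formal solution at $0$, then it has a solution holomorphic on $\Delta_r$.
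\end{Lemma}

\begin{proof}
Apply the theorem to the system $P(\partial)u=f$, $\bar\partial u=0$. As $f$ is holomorphic, the compatibility conditions reduce to $q(\partial)f=0$ for the rows with $q(\partial)P(\partial)=0$. The formal solution shows that $q(\partial)f$ vanishes to infinite order at $0$, hence on $\Delta_r$.
\end{proof}

\section{The invariant manifold and its normal bundle}\label{manifold}

In this section and the next we assume $E\neq0$, since otherwise every formal series converges along $E$. We look for $\phi:(E,0)\to(\C^n,0)$ and $P:(E,0)\to GL_n(\C)$ such that
\begin{equation}\label{pair}
F\circ\phi=\phi\circ R,\qquad (DF\circ\phi)\,P=(P\circ R)\,A,\qquad \phi(x)=x+O(x^2),\qquad P(0)=\id .
\end{equation}

\begin{Proposition}\label{newton}
If $F$ is formally linearizable and \eqref{Br} holds, then \eqref{pair} has a holomorphic solution.
\end{Proposition}

A formal linearization $\Phi$ gives the formal solution $(\Phi|_E,D\Phi|_E)$. In the presence of resonances it may diverge, so we need to describe the freedom in its choice. We write $g\equiv_m g'$ if $g-g'$ has order $\geq m$.

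\begin{Lemma}\label{symmetry}
Let $(\hat\phi,\hat P)$ be a formal solution of \eqref{pair}, and let $m\geq2$.
\begin{enumerate}
\item The series $W=\hat P^{-1}D\hat\phi$ takes its values in $\operatorname{End}(E)$, and $W(0)=\id$.
\item If $v$ has order $\ge m$ and $v\circ R=Av$, there is a formal solution $(\hat\phi',\hat P')$ with $\hat\phi'\equiv_{2m}\hat\phi+\hat Pv$ and $\hat P'\equiv_m\hat P$.
\item If $Z(0)=0$ and $(Z\circ R)A=AZ$, then $(\hat\phi,\hat P(\id+Z))$ is a formal solution.
\end{enumerate}
\end{Lemma}

\begin{proof}
Differentiating the first equation of \eqref{pair} and using the second gives $(W\circ R)R=AW$. So the nonzero Taylor coefficients of the columns of $W$ are eigenvectors of $A$ with eigenvalues of modulus $1$. They belong to $E$, which proves (1).

For the same reason $v$ takes its values in $E$. Then $\psi=\id+W^{-1}v$ commutes with $R$, and $(\hat\phi\circ\psi,\hat P\circ\psi)$ is a solution. Since $\hat\phi\circ\psi\equiv_{2m}\hat\phi+D\hat\phi\,W^{-1}v=\hat\phi+\hat Pv$, we get (2). Assertion (3) is immediate.
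\end{proof}

\begin{Lemma}\label{linalg}
Let $T$ be an endomorphism of $\C^q$. There is a constant $C$ with the following property. Suppose that every eigenvalue of $T$ different from $\mu\in\C$ is at distance at least $\epsilon\in(0,1]$ from $\mu$. If $(\mu-T)u=f$ has a solution, it has one with $|u|\le C\epsilon^{-q}|f|$.
\end{Lemma}

\begin{proof}
On a Jordan block with eigenvalue different from $\mu$, invert $\mu-T$ by a finite geometric series. On the other blocks $\mu-T$ is one of finitely many fixed nilpotent matrices, and we use a fixed right inverse on its image.
\end{proof}

\begin{proof}[Proof of Proposition \ref{newton}]
For a series $g=\sum g_\alpha x^\alpha$ put $|g|_r=\sum|g_\alpha|r^{|\alpha|}$, with the maximum norm on vectors and the operator norm on matrices. This norm is submultiplicative and $|g\circ R|_r=|g|_r$. If $g$ has order $\ge m$ and $\theta\le1$, then $|g|_{\theta r}\le\theta^m|g|_r$. Fix $\rho>0$ such that the series of $F$ and $DF$ converge absolutely on the closed polydisc of radius $\rho$. Then $|F\circ\phi|_r$ and $|DF\circ\phi|_r$ are uniformly bounded for $|\phi|_r\le\rho$. Below, $C$ denotes constants independent of $m$, and $\Omega_m=\omega_1(2m)^{-n^2}$.

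For $m=2,4,8,\dots$ we construct $r_m>0$ and a formal solution $(\hat\phi,\hat P)$, depending on $m$, whose truncations $\phi_m,P_m$ to degrees $<m$ satisfy
\begin{equation}\label{induc}
|\phi_m|_{r_m}\le\rho\Big(1-\frac1m\Big),\qquad |P_m-\id|_{r_m}\le\frac12\Big(1-\frac1m\Big).
\end{equation}
For $m=2$ it is enough to take $r_2$ small. Assume \eqref{induc}; then $|P_m^{-1}|_{r_m}\le2$. Put $\theta_m=(C_1m\Omega_m)^{-1/m}$, where $C_1$ is a large constant independent of $m$.

\emph{Correction of $\phi$.} Write $\hat\phi=\phi_m+P_m\hat u$, with $\hat u$ of order $\geq m$. Since $(DF\circ\phi_m)P_m\equiv_m(P_m\circ R)A$, the first equation of \eqref{pair} gives
\begin{equation}\label{hom1}
\hat u\circ R-A\hat u\equiv_{2m}f:=(P_m\circ R)^{-1}(F\circ\phi_m-\phi_m\circ R),\qquad |f|_{r_m}\le C .
\end{equation}
So the equations $(\lambda^\alpha-A)u_\alpha=f_\alpha$, $m\le|\alpha|<2m$, are solvable. By Lemma \ref{linalg}, the congruence \eqref{hom1} has a solution $u$ involving only these degrees, with $|u|_{r_m}\le C\Omega_m$.

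Apply Lemma \ref{symmetry}(2) to the truncation $v$ of $u-\hat u$ to degrees $<2m$. We get a new formal solution, still denoted by $(\hat\phi,\hat P)$, with $\hat\phi\equiv_{2m}\phi_m+P_mu$ and $\hat P\equiv_mP_m$. The truncation $\phi_{2m}$ of $\hat\phi$ satisfies
\[
|\phi_{2m}-\phi_m|_{\theta_mr_m}\le C\Omega_m\theta_m^m\le\frac{\rho}{2m}.
\]

\emph{Correction of $P$.} Write $\hat P=P_m(\id+\hat Q)$, with $\hat Q$ of order $\geq m$. The series
\[
f'=(P_m\circ R)^{-1}(DF\circ\phi_{2m})P_m-A
\]
has order $\ge m$, and $|f'|_{\theta_mr_m}\le C$. The second equation of \eqref{pair} gives
\[
(\hat Q\circ R)A-A\hat Q\equiv_{2m}f' .
\]
Apply Lemma \ref{linalg} to the operator $Q\mapsto AQA^{-1}$. The divisors are the numbers $\lambda^\alpha-\lambda_j/\lambda_i$, and the nonzero ones have modulus at least $\omega_1(2m)/C$. Hence this congruence has a solution $Q$, involving only degrees in $[m,2m)$, with $|Q|_{\theta_mr_m}\le C\Omega_m$.

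Apply Lemma \ref{symmetry}(3) to the truncation $Z$ of $Q-\hat Q$ to degrees $<2m$. This leaves $\hat\phi$ unchanged and gives $\hat P\equiv_{2m}P_m(\id+Q)$. With $r_{2m}=\theta_m^2r_m$ we obtain $|P_{2m}-P_m|_{r_{2m}}\le 1/(4m)$. So \eqref{induc} holds for $2m$.

By \eqref{Br}, the sum of $m^{-1}\log(C_1m\Omega_m)$ over the powers of $2$ is finite. Therefore $r_m$ decreases to some $r>0$. As $\phi_{2m}\equiv_m\phi_m$ and $P_{2m}\equiv_mP_m$, the formal limits $\phi,P$ exist and solve \eqref{pair}. By \eqref{induc} they converge on $\Delta_r$.
\end{proof}

\section{Convergence along the space of bounded orbits}\label{along}

We treat the two factors of the Jordan decomposition of $F$ in turn. Small divisors occur only for the first one.

\subsection{The semi-simple part}

\begin{Proposition}\label{semisimple}
If $F$ is formally linearizable and \eqref{Br} holds, then $F$ splits along $E$.
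\end{Proposition}

Say that an endomorphism $T$ of a vector space $V$ has the \emph{Fitting property} if the sequences $\ker T^q$ and $T^qV$ are both stationary. In this case $V=\ker T^q\oplus T^qV$ for large $q$. Linear maps which intertwine two such endomorphisms respect these decompositions.

\begin{Lemma}\label{fitting}
If $T$ has the Fitting property on an invariant subspace $V'$ and on $V/V'$, then it has it on $V$.
\end{Lemma}

\begin{proof}
Suppose that all four sequences are constant from $q$ on, and let $s\geq2q$. If $T^sv=0$, then $T^qv\in V'$, and hence $T^{2q}v=0$. For any $v$ we can write $T^qv=T^sv_1+v'$ with $v'\in V'$. Then $T^{2q}v=T^{s+q}v_1+T^qv'$ belongs to $T^sV$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{semisimple}]
Let $(\phi,P)$ be given by Proposition \ref{newton}. By Lemma \ref{symmetry}(1), $P(x)$ maps $E$ onto the tangent space of $\phi(E)$ at $\phi(x)$. After the holomorphic change of coordinates $(x,y)\mapsto\phi(x)+P(x)(0,y)$, equations \eqref{pair} therefore give
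\[
F(x,y)=\big(Rx+O(y),\ A'y+O(y^2)\big),
\]
where $A'$ is induced by $A$ on $\C^n/E$. For small $r$, $F^*$ acts on $\cA_r$ and preserves the ideals $I^k$. On $I^k/I^{k+1}$ it acts by $g(x,y)\mapsto g(Rx,A'y)$.

Fix $j$ and let $T=F^*-\lambda_j$. Decompose $I^k/I^{k+1}$ into two invariant subspaces: the series whose monomials $z^\alpha$ all satisfy $\lambda^\alpha=\lambda_j$, and the series whose monomials all satisfy $\lambda^\alpha\neq\lambda_j$. On the first subspace $T$ is nilpotent. On the second, $T$ is inverted coefficient by coefficient in $x$. On terms of total degree $m$, the inverse has norm at most $C_k\omega_k(m)^{-q_k}$, where $q_k$ is the number of monomials of degree $k$ in $y$. By \eqref{Br} and monotonicity, $\log\omega_k(m)=o(m)$. So this inverse preserves convergence on the \emph{same} polydisc $\Delta_r$.

Thus $T$ has the Fitting property on each $I^k/I^{k+1}$, and by Lemma \ref{fitting} on each $\cA_r/I^k$. The components of $z_j$ in the generalized kernels of $T$ on these quotients are compatible. They define $\zeta_j\in\cA_r$ such that $T^q\zeta_j\to0$ in the $I$-adic topology as $q\to\infty$.

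Modulo $I$, and modulo $\fm^2$, the function $z_j$ already lies in the generalized kernel. Hence $\zeta_j=z_j$ modulo each of these ideals, and $\zeta=(\zeta_j)$ belongs to $\cG$. Since $I^k\subset\fm^k$, we have $\zeta_j\circ F_s=\lambda_j\zeta_j$ and
\[
X\zeta_j=\sum_{q\ge1}\frac{(-1)^{q-1}}{q\,\lambda_j^q}\,T^q\zeta_j .
\]
This series converges in $\cA_r$ for the $I$-adic topology. Its sum lies in $I$, because $T\zeta_j\in I$. So $F$ splits in the coordinates $\zeta$.
\end{proof}

\subsection{The unipotent part}

\begin{Proposition}\label{unipotent}
If $F$ is formally linearizable and splits along $E$, then it has a formal linearization which converges along $E$.
\end{Proposition}

We work in coordinates where $F=S\circ\exp X$, with $X$ as in the definition of splitting. Call a map or a vector field \emph{equivariant} if it commutes with $S$, that is, if it contains only resonant monomials. The field $X$ is equivariant. There is an equivariant formal map $\Phi$, tangent to the identity, with $\Phi_*N=X$. We must find such a map in $\cG$.

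Label the coordinates by Jordan chains as $z_{i,j}$, $1\le i\le b$, $0\le j\le d_i$, so that
\[
z_{i,j}\circ S=\mu_iz_{i,j},\qquad Nz_{i,j}=z_{i,j+1},\qquad z_{i,d_i+1}=0 .
\]
Put $u=(z_{1,0},\dots,z_{b,0})$. Give $z_{i,j}$ the \emph{weight} $j$ if $|\mu_i|=1$, and $j+1$ otherwise. The variables of weight $0$ are exactly the variables $x$. So a weighted homogeneous element of $\cA_r$ is a polynomial in $y$, and is holomorphic. A vector field has weight $k$ if it raises weights by $k$; thus $N$ has weight $1$.

A formal map $\Psi$ is \emph{filtered} if each $\Psi_{i,j}$ contains only monomials whose weight is at least that of $z_{i,j}$. Keeping the monomials for which equality holds gives its \emph{principal part} $\Psi^0$. Filtered maps tangent to the identity form a group, and $\Psi\mapsto\Psi^0$ is a homomorphism.

\begin{Lemma}\label{principal}
After an equivariant change of coordinates in $\cG$, the map $\Phi$ can be chosen filtered with $\Phi^0=\id$.
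\end{Lemma}

\begin{proof}
Take the functions $X^jz_{i,0}$, $j\le d_i$, as new coordinates $z_{i,j}$. This change is equivariant, and it belongs to $\cG$ because $X$ vanishes on $E$. We now have $\Phi_{i,j}=N^j\Phi_{i,0}$.

If $|\mu_i|\ne1$, equivariance forces each monomial of $\Phi_{i,0}$ to contain a variable $z_{l,j}$ with $|\mu_l|\neq1$. Such a monomial has weight $\geq1$, and it depends only on $u$ if its weight is $1$. Consequently $\Phi$ is filtered, and
\[
\Phi^0_{i,j}=N^j\varphi_i(u)
\]
for a formal map $\varphi$ of $(\C^b,0)$ tangent to the identity. It follows that $X$ has only terms of weight $\ge1$, and that its part $X_1$ of weight $1$ equals $\Phi^0_*N$. The field $X_1$ is holomorphic. With $\psi=\varphi^{-1}$ we have
\begin{equation}\label{poly}
X_1^{d_i+1}\psi_i(u)=0 .
\end{equation}

We now replace $\psi$ by a convergent solution of \eqref{poly}, using normal coordinates. For $v\in\C^b$, let $\iota v$ be the point with $z_{i,d_i}=d_i!\,v_i$ and all other coordinates zero. Put
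\[
\Exp(v)=u\big(\exp X_1(\iota v)\big).
\]
This is a holomorphic germ, with linear part $u(e^N\iota v)=v$.

The map $\Phi^0$ commutes with the dilations $\delta_t:z_{i,j}\mapsto t^jz_{i,j}$. Hence $\delta_t^{-1}\circ\exp X_1\circ\delta_t=\exp tX_1$, as for $N$. Since $u\circ\delta_t=u$, we get
\[
u\big(\exp tX_1(\iota v)\big)=\Exp(t^{d_1}v_1,\dots,t^{d_b}v_b).
\]
By \eqref{poly}, the value of $\psi_i$ on the left hand side is a polynomial in $t$ of degree $\le d_i$. So the $i$-th component of $\kappa=\psi\circ\Exp$ contains only monomials $v^\alpha$ with $\sum_ld_l\alpha_l\le d_i$. This property is preserved by linear combinations and by composition. It therefore passes to $\kappa^{-1}$, which is the formal limit of the iteration $\sigma\mapsto\id-(\kappa-\id)\circ\sigma$ started at $\id$.

By Leibniz's rule, $X_1^{d_i+1}\psi^\alpha=0$ whenever $\sum_ld_l\alpha_l\le d_i$. Thus the \emph{convergent} map
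\[
\xi=\Exp^{-1}=\kappa^{-1}\circ\psi
\]
also satisfies \eqref{poly}. Keep in $\xi_i$ only the monomials with the same weight and the same $S$-eigenvalue as $z_{i,0}$. This preserves \eqref{poly}, because $X_1$ is homogeneous and equivariant.

The functions $X_1^j\xi_i$, $j\le d_i$, now define an equivariant change of coordinates in $\cG$ which preserves weights and transforms $X_1$ into $N$. In the new coordinates $\Phi$ is still filtered, and $\Phi^0$ preserves $N$. We replace $\Phi$ by $\Phi\circ(\Phi^0)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unipotent}]
Start from Lemma \ref{principal}, and fix $r$ such that $X$ has components in $\cA_r$. Suppose that $\Phi-\id$, viewed as a vector field, has only terms of weight $\geq k\geq1$. Let $\hat\eta$ be its part of weight $k$. The equation $D\Phi\cdot Nz=X\circ\Phi$ shows that $X-N$ has only terms of weight $\geq k+1$, and that its part of weight $k+1$ satisfies
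\begin{equation}\label{hom2}
[N,\hat\eta]=X_{k+1},\qquad\text{where }[N,\eta]=D\eta\cdot Nz-N\eta .
\end{equation}
A vector field of weight $k$ is given by finitely many functions of $x$. The coefficients of $N$ do not involve $x$, so \eqref{hom2} is a constant coefficient system for these functions. By Lemma \ref{EM} it has a solution $\eta$ of weight $k$ with components in $\cA_r$. The operator $[N,\cdot]$ preserves the degree and commutes with $S$, so we can take $\eta$ equivariant and of order $\geq2$.

Substitution of $\id+\eta$ differs from the identity by an operator which raises weights, so it is an automorphism of $\cA_r$ \emph{with the same $r$}. Replace $X$ by its pull-back under $\id+\eta$, and $\Phi$ by
\[
(\id+\eta)^{-1}\circ\Phi\circ\exp(\eta-\hat\eta).
\]
As $\eta-\hat\eta$ commutes with $N$ and $S$, this is an equivariant formal linearization of the new field. It differs from the identity by terms of weight $\geq k+1$.

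By induction we obtain $\eta_1,\eta_2,\dots$. In the infinite composition $(\id+\eta_1)\circ(\id+\eta_2)\circ\cdots$, each weighted homogeneous part is eventually constant. The limit is an equivariant element of $\cG$ which pulls $X$ back to $N$, and hence $F$ back to $A$. Composing it with the previous changes of coordinates gives a formal linearization of the original germ with components in $\cA$.
\end{proof}

\section{Estimate of the solution to the flat homological equation}\label{homological}

In this section $V$ and $W$ are finite dimensional real vector spaces, and $M\in GL(W)$ is arbitrary. We consider $U=Se^N\in GL(V)$ with all eigenvalues of modulus $1$, and we put $E=\ker N$. Choose a Euclidean norm on $V$ for which $S$ is an isometry, and let $B$ be the open unit ball. Fix a smooth function $0\le\chi\le1$, supported in $\{|z|\le1/2\}$ and equal to $1$ near $0$. Fix also a ball $B'$ centered at $0$ on which $\chi=\chi\circ U=1$.

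\begin{Proposition}\label{flathom}
\begin{enumerate}
\item Let $g:B\to W$ be smooth and flat along $E$. There is a smooth map $\phi:B\to W$, flat along $E$, such that $\phi\circ U-M\phi=g$ on $B'$.
\item Let $G(z,w)$ be a smooth $W$-valued map, defined near $\overline B\times\{0\}\subset V\times W$ and flat along $E\times\{0\}$. There is a smooth germ $\phi$, flat along $E$, such that $\phi(Uz)-M\phi(z)=G(z,\phi(z))$ near $0$.
\end{enumerate}
\end{Proposition}

If $N=0$ we take $\phi=0$, so assume $N\neq0$. For $z\in B\setminus E$, let $\sigma(z)$ be the largest interval of integers containing $0$ such that $U^lz\in B$ for all $l\in\sigma(z)$. It is finite, because $|U^lz|=|e^{lN}z|$ and $e^{tN}z$ is a nonconstant polynomial in $t$. Let $\tau(z)$ be its cardinality. Then $\tau(U^lz)=\tau(z)$ for $l\in\sigma(z)$. Note that $|Nz|$ is comparable to the distance from $z$ to $E$.

\begin{Lemma}\label{escape}
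Let $\nu=\dim V$. There is a constant $C$ such that, for $z\in B\setminus E$,
\[
|Nz|\le C\tau(z)^{-1},\qquad\text{and}\qquad |Nz|\geq C^{-1}\tau(z)^{-\nu}\quad\text{if }|z|\le1/2 .
\]
\end{Lemma}

\begin{proof}
The first bound is trivial if $\tau(z)\le4\nu$. Otherwise, put $s=\lfloor\tau(z)/(4\nu)\rfloor$. Then $\sigma(z)$ contains the integers $0,s,\dots,\nu s$ or their opposites. The polynomial $p(t)=e^{tN}z$ has degree $\le\nu$ and is bounded by $1$ at these points. Lagrange interpolation gives $|Nz|=|p'(0)|\le C/s$.

For the second bound, take $1\le l\le\tau(z)$ with $U^lz\notin B$. Then $1/2\le|e^{lN}z-z|\le Cl^\nu|Nz|$.
\end{proof}

An orbit which starts close to $E$ may leave $B$ and come back far from $E$. We therefore use a Green operator which stops at the first exit. Let $\pi_+$ and $\pi_-$ be the spectral projections of $M$ for the eigenvalues of modulus $>1$ and $\le1$. Put
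\[
K_m(z)=-\prod_{l=0}^m\chi(U^lz)\,M^{-m-1}\pi_+\quad(m\ge0),\qquad
K_m(z)=\prod_{l=m}^0\chi(U^lz)\,M^{-m-1}\pi_-\quad(m<0),
\]
and
\[
\cK g(z)=\sum_{m\in\Z}K_m(z)\,g(U^mz),\qquad z\in B\setminus E .
\]

\begin{Lemma}\label{green}
Each $z\in B\setminus E$ has a neighborhood on which all the $K_m$ with $m\notin\sigma(z)$ vanish. For every $k$ there is $C_k$ such that $|D^kK_m(z)|\le C_k\tau(z)^{C_k}$ for all $m$. Finally, $(\cK g)\circ U-M\cK g=g$ on $B'\setminus E$.
\end{Lemma}

\begin{proof}
If $m\notin\sigma(z)$, then $K_m$ contains a factor $\chi\circ U^l$ with $l$ adjacent to $\sigma(z)$. These two factors vanish near $z$. If $m\in\sigma(z)$, then $K_m$ has at most $\tau(z)$ cut-off factors, and the matrices $U^l$ and $M^{-m-1}\pi_\pm$ which occur are bounded by a polynomial in $\tau(z)$. This gives the estimate. On $B'$ we have $K_{m-1}(Uz)=MK_m(z)$ for $m\neq0$, and $K_{-1}(Uz)-MK_0(z)=\pi_-+\pi_+=\id$. This gives the last assertion.
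\end{proof}

\begin{proof}[Proof of Proposition \ref{flathom}]
(1) By Taylor's formula and Lemma \ref{escape}, all derivatives of $g$ are $O(\tau^{-q})$ on the support of $\chi$, for every $q$. By Lemma \ref{green}, $\phi=\cK g$ is smooth on $B\setminus E$ and its derivatives are also $O(\tau^{-q})$ for every $q$. It vanishes for $|z|>1/2$, so by Lemma \ref{escape} its derivatives are $O(|Nz|^q)$ for every $q$. Its extension by $0$ on $E$ is therefore smooth and flat along $E$, and it solves the equation.

(2) Let $O=\{z\in B\setminus E:\tau(z)\ge\tau_0\}$, where $\tau_0$ is large. This set is open, and it contains the \emph{segment} $\{U^lz:l\in\sigma(z)\}$ of each of its points. By Lemma \ref{escape} it contains the complement of $E$ in a neighborhood of $0$. For $z\in O$ and $|w|\le1/\tau(z)$, flatness gives
\begin{equation}\label{Gsmall}
|D^kG(z,w)|\le C_{k,q}\,\tau(z)^{-q}\qquad\text{for all }k,q .
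\end{equation}
By Lemma \ref{green} we can fix $\tau_0$ so that, on $O$,
\begin{equation}\label{contract}
\sum_m|K_m(z)|\,\sup_w|G(U^mz,w)|\le\frac1{\tau(z)},\qquad
\sum_m|K_m(z)|\,\sup_w|D_wG(U^mz,w)|\le\frac12 ,
\end{equation}
where the suprema are taken over $|w|\le1/\tau(z)$.

Define $\phi_0=0$ and $\phi_{i+1}=\cK\big(G(\cdot,\phi_i)\big)$ on $O$. By \eqref{contract}, applied on each segment, $|\phi_i|\le1/\tau$ and the smooth maps $\phi_i$ converge uniformly to a solution of $\phi=\cK(G(\cdot,\phi))$.

It remains to estimate derivatives. Fix $z\in O$. For $l\in\sigma(z)$ and $z'$ near $z$, put $w_{l,i}(z')=\phi_i(U^lz')$. Then
\begin{equation}\label{segment}
w_{l,i+1}(z')=\sum_{m\in\sigma(z)}K_{m-l}(U^lz')\,G\big(U^mz',w_{m,i}(z')\big).
\end{equation}
Let $b_{k,i}=\max_{l\in\sigma(z)}|D^kw_{l,i}(z)|$. We claim that $b_{k,i}\le C'_{k,q}\tau(z)^{-q}$ for all $k,q$, with constants independent of $i$ and $z$. For $k=0$ this follows from \eqref{Gsmall}.

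Assume the claim for orders $<k$, and differentiate \eqref{segment} $k$ times at $z$. The terms containing some $D^kw_{m,i}$ have a sum bounded by $b_{k,i}/2$, by \eqref{contract}. Every other term is the product of $G$ or one of its derivatives, of derivatives of $w_{m,i}$ of order $<k$, and of factors bounded by a polynomial in $\tau(z)$. So \eqref{Gsmall} gives
\[
b_{k,i+1}\le\tfrac12b_{k,i}+C''_{k,q}\,\tau(z)^{-q}.
\]
Since $b_{k,0}=0$, the claim follows.

By Ascoli's theorem, $\phi$ is smooth on $O$ and its derivatives are $O(\tau^{-q})$ for every $q$. As in (1), it extends near $0$ to a smooth map, flat along $E$. It solves the equation by Lemma \ref{green}.
\end{proof}

\section{Removal of the flat remainder}\label{removal}

In this section $A\in GL_d(\R)$, and $F$ is a germ of smooth diffeomorphism of $(\R^d,0)$. The proof of Theorem \ref{flat} enlarges, step by step, the subspace along which $F-A$ is flat.

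\begin{Lemma}\label{center}
If $F-A$ is flat along $E$, there is a smooth germ $h$ such that $h-\id$ is flat along $E$ and $h^{-1}\circ F\circ h-A$ is flat along $E^c$.
\end{Lemma}

\begin{proof}
Write $F=A+g$. Write points as $z+v$, with $z\in E^c$ and $v\in E^h:=E^s\oplus E^u$. Let $U$ and $A_h$ be the restrictions of $A$ to these two spaces, and let $\iota$ be the inclusion of $E^h$ in $\R^d$. We use Proposition \ref{flathom} on $V=E^c$, scaling the norm so that $\overline B$ lies in the domain of $g$.

First we look for $h(z+v)=z+v+\phi(z)+Q(z)v$ with $F\circ h-h\circ A=O(|v|^2)$. This means
\begin{align*}
\phi(Uz)-A\phi(z)&=g(z+\phi(z)),\\
Q(Uz)-AQ(z)A_h^{-1}&=Dg(z+\phi(z))\,(\iota+Q(z))\,A_h^{-1}.
\end{align*}
Proposition \ref{flathom}(2), with $w=(\phi,Q)$, gives a solution which is flat along $E$. After conjugation by $h$, the map $g$ is still flat along $E$, and in addition $g$ and $Dg$ vanish on $E^c$. Rescale the norm again, so that this holds near $\overline B$.

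Next we look for a formal series $\id+\sum_{k\geq2}h_k(z,v)$ conjugating $A$ to $F$, with $h_k$ a homogeneous polynomial of degree $k$ in $v$. The equation in degree $k$ is
\[
h_k(Uz,A_hv)-Ah_k(z,v)=G_k(z,v),
\]
where $G_k$ is the part of degree $k$ in $v$ of the Taylor series of $g(z+v+\sum_{2\le j<k}h_j)$. Indeed, $h_k$ does not occur on the right because $Dg=0$ on $E^c$.

The coefficients of $G_k$ are smooth on $B$ and flat along $E$. Proposition \ref{flathom}(1), applied to the operator $M:p\mapsto A\circ p\circ A_h^{-1}$ on homogeneous polynomial maps, gives $h_k$ smooth on $B$ and flat along $E$. All these equations hold on the same ball $B'$. By Borel's theorem the series is the Taylor series along $E^c$ of a smooth germ, and this germ completes the conjugation.
\end{proof}

\begin{Lemma}\label{hyp}
Let $L\subset L'$ be $A$-invariant subspaces such that the eigenvalues of $A$ on $L'/L$ have modulus $<1$. If $F-A$ is flat along $L$, there is a smooth germ $h$ such that $h-\id$ is flat along $L$ and $h^{-1}\circ F\circ h-A$ is flat along $L'$.
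\end{Lemma}

\begin{proof}
Multiplying $F-A$ by a cut-off function with small support, we may assume that $F$ is a diffeomorphism of $\R^d$ equal to $A$ outside a compact set. The chain rule then gives $\sup|D^kF^{-l}|\le C_k^l$ for $k,l\ge1$. The map $\gamma=F^{-1}\circ A-\id$ has compact support and is flat along $L$. The maps $h_l=F^{-l}\circ A^l$ satisfy
\[
(h_{l+1}-h_l)(z)=\int_0^1DF^{-l}\big(A^lz+t\gamma(A^lz)\big)\,\gamma(A^lz)\,dt .
\]
For $z$ in a bounded subset of $L'$, the distance from $A^lz$ to $L$ is $O(\theta^l)$ for some $\theta<1$. So all derivatives of $\gamma$ at $A^lz$ are $O(\theta^{ql})$ for every $q$. Enlarging $C_k$, we get
\[
|D^k(h_{l+1}-h_l)(z)|\le C_{k,q}\,(C_k\theta^q)^l .
\]
Taking $q$ large, we see that every derivative of $h_l$ converges locally uniformly on $L'$. By Borel's theorem the limit jets are those of a smooth germ $h$. Each $h_l-\id$ is flat along $L$, hence so is $h-\id$. Since $F\circ h_{l+1}=h_l\circ A$, the map $F\circ h-h\circ A$ is flat along $L'$.
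\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Apply Lemma \ref{center}, then Lemma \ref{hyp} with $L=E^c$ and $L'=E^c\oplus E^s$. Finally, apply Lemma \ref{hyp} to the inverse maps, with $L=E^c\oplus E^s$ and $L'=\R^d$. The last remainder is flat along $\R^d$, so it is zero. Each of the three conjugacies differs from the identity by a map which is flat along $E$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{Sufficiency in Theorem \ref{criterion}, and Theorem \ref{main}}

Let $\Phi$ be a formal linearization converging along $E$. By Borel's theorem there is a smooth germ $H$ whose Taylor series in $(y,\bar y)$ along $E$ is $\Phi$. Then $\bar\partial H$ and $F\circ H-H\circ A$ are flat along $E$. Theorem \ref{flat}, applied to $H^{-1}\circ F\circ H$, gives a smooth germ $h$ tangent to the identity, with $F\circ h=h\circ A$ and $\bar\partial h$ flat along $E$. This proves sufficiency in Theorem \ref{criterion}.

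Under the assumptions of Theorem \ref{main}, such a $\Phi$ exists by Propositions \ref{semisimple} and \ref{unipotent}. To prove the last assertion of that theorem, consider the complex structure $J=(Dh)^{-1}\circ i\circ Dh$. Since $F$ is holomorphic,
\begin{equation}\label{J}
J(Az)=A\,J(z)\,A^{-1},
\end{equation}
and $J-i$ is flat along $E$. If $z\in E\oplus E^s$ is small, its forward orbit stays near $0$ and approaches $E$ exponentially fast. Differentiate the identity $J-i=A^{-l}\,\big((J-i)\circ A^l\big)\,A^l$ any number of times at $z$, and let $l\to\infty$. As in Lemma \ref{hyp}, flatness beats the exponential growth of $A^{\pm l}$. So $J-i$, and hence $\bar\partial h$, is flat at $z$. Backward orbits give the same conclusion on $E\oplus E^u$. \qed

\subsection{Necessity in Theorem \ref{criterion}}

Let $h$ be a germ of smooth diffeomorphism fixing $0$, with $F\circ h=h\circ A$. As $Dh(0)$ commutes with $A$, we may assume $Dh(0)=\id$. Setting $\bar z=0$ in the Taylor series of $h$ gives a formal linearization. By Proposition \ref{unipotent}, it is enough to show that $F$ splits along $E$.

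Write $S=S_eS_h$, with $S_e$ diagonal unitary and $S_h$ diagonal positive. Let $\mathbb T$ be the closure of the group generated by $S_e$. Let $\Gamma$ be the abelian group generated by $\mathbb T$, $S_h$ and the $e^{tN}$, $t\in\R$. Define $J$ as above; it satisfies \eqref{J}.

For $x$ in a small polydisc $\Delta\subset E$, let $j_k(x)$ be the Taylor polynomial of order $k$ of $w\mapsto J(x+w)$. Linear maps act on such polynomials by $(\gamma\cdot p)(w)=\gamma\,p(\gamma^{-1}w)\,\gamma^{-1}$, and \eqref{J} gives $j_k(Rx)=A\cdot j_k(x)$. So the $A$-orbit of $j_k(x)$ is bounded.

In this finite dimensional representation $S_e$ generates a bounded group, $S_h$ is diagonalizable with positive eigenvalues, and $e^{tN}$ is a unipotent one-parameter group. These operators commute. A vector with bounded $A$-orbit is therefore fixed by $S_h$ and by all $e^{tN}$. These maps fix $E$ pointwise, so
\begin{equation}\label{Gamma}
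j_k(\gamma x)=\gamma\cdot j_k(x)
\end{equation}
holds for $\gamma=S_h$ and $\gamma=e^{tN}$. It then holds for $S_e=AS_h^{-1}e^{-N}$, and by continuity for all $\gamma\in\Gamma$.

For $k=0$ we see that $J(x)$ commutes with $S_h$ and $N$, so it preserves $E=\ker(S_h-\id)\cap\ker N$. Thus $h(\Delta)$ is a complex submanifold, tangent to $E$ at $0$. Shrinking $\Delta$ and making a holomorphic change of coordinates tangent to the identity, we may assume that $h(\Delta)$ is an open subset $D$ of $E$.

By \eqref{Gamma}, the maps $\tilde\gamma=h\circ\gamma\circ h^{-1}$, $\gamma\in\Gamma$, satisfy the Cauchy--Riemann equations to infinite order along $D$. They act on $\cO(D)[[y]]$ and preserve $I$. The one-parameter group $h\circ e^{tN}\circ h^{-1}$ fixes $D$ pointwise, so its generator is a derivation $X$ of this algebra with components in $I$.

Let $\gamma_j$ be the $j$-th diagonal entry of $\gamma\in\mathbb T$. Using the Haar probability measure, put
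\[
\zeta_j'=\int_{\mathbb T}\gamma_j^{-1}\,(z_j\circ\tilde\gamma)\,d\gamma\ \in\cO(D)[[y]] .
\]
On jets of a given order along $\Delta$ of smooth functions, $S_h^*$ is annihilated by a polynomial with simple roots. Hence the same is true of $\tilde S_h^*$ on each $\cO(D)[[y]]/I^k$. Let $\zeta_j$ be the component of $\zeta'_j$ for the eigenvalue $|\lambda_j|$ of $\tilde S_h^*$.

Then $\zeta_j\circ\tilde S=\lambda_j\zeta_j$. Moreover $\zeta_j=z_j$ modulo $\fm^2$, and $\zeta_j\in I$ if $z_j\in I$, so $\zeta\in\cG$. In the coordinates $\zeta$ we have $F=S\circ\exp X$, where $X$ commutes with $S$ and has linear part $N$. This is the Jordan decomposition of $F$, and so $F$ splits along $E$. \qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{sharp}]
There is no resonance, and \eqref{Br} is the Brjuno condition for $\theta$. So (1) implies (2) by Theorem \ref{main}, and (2) clearly implies (3).

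If $\theta$ is not a Brjuno number, Yoccoz's theorem states that every neighborhood of $0$ contains a nonzero periodic orbit of $t\mapsto e^{2\pi i\theta}t+t^2$ (\cite{Yo95}; see also \cite[\S11]{Mi06}). Take an eigenvector $v$ of $A$ and a linear form $\ell$ with $\ell(v)=1$. The germ $Az+\ell(z)^2v$ induces this polynomial on $\C v$. It is not topologically conjugate to $A$, which has no nonzero periodic point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{henon}]
The linear part of this map $F$ is conjugate to $A(x,y)=\lambda(x+y,y)$. So $F$ is smoothly linearizable by Corollary \ref{sharp}. A real analytic linearization, normalized to be tangent to the identity, would give a holomorphic one on setting $\bar z=0$. We exclude the latter by a polynomial inequality, in the spirit of \cite{Il79,PM01}.

Suppose that $F\circ\Phi=\Phi\circ A$, with $\Phi$ invertible at $0$ and holomorphic near the closed polydisc of radius $r$. Let $\Phi=\sum\Phi_k$ be its expansion in homogeneous polynomials. For $l\geq0$, the germ $\Phi\circ A^l=F^l\circ\Phi$ extends holomorphically near that polydisc. Cauchy's estimates give $|\Phi_k(w+l,1)|\le C_lr^{-k}$ for $|w|\le1$. Hence, for every $L>0$, we have $|\Phi_k(w,1)|\le C'_Lr^{-k}$ on $[0,L]$.

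The coefficient of $w^k$ in $\Phi_k(w,1)$ is $\Phi_k(1,0)$. Chebyshev's inequality for the leading coefficient gives $|\Phi_k(1,0)|\le C'_L(4/(Lr))^k$. As $L$ is arbitrary, $\phi(x)=\Phi(x,0)$ is entire.

From $F(\phi(x))=\phi(\lambda x)$, every point $\phi(x)$ has a bounded orbit $(y_{l-1},y_l)_{l\in\Z}$. Along such an orbit $y_l^2=y_{l+1}-2\lambda y_l+\lambda^2y_{l-1}$, so $\sup_l|y_l|\le4$. By Liouville's theorem $\phi$ is constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{real}]
For a diffeomorphism $F$, apply Theorem \ref{main} to its complexification. The map $\zeta=h^{-1}$ satisfies $\zeta\circ F=A\zeta$. Since $A$ is real, the real part of $\zeta|_{\R^n}$ satisfies the same equation, and it is tangent to the identity.

Now consider a vector field with linear part $L$ and flow $\varphi_t$. Up to a nonzero constant factor, a divisor of $e^{tL}$ is $e^{t\delta}-1$, where $\delta=\langle\alpha,\ell\rangle-\ell_j$. Its modulus is at least $c\min(1,\operatorname{dist}(t\delta,2\pi i\Z))$. The set of $t\in[1,2]$ such that $|t\delta-2\pi iq|<(1+|\alpha|)^{-n-1}$ for some integer $q\neq0$ has measure $O((1+|\alpha|)^{-n-1})$. By the Borel--Cantelli lemma, there is a $t\in[1,2]$ for which this inequality occurs for only finitely many $\alpha$. The case $q=0$ is controlled by the assumption on $\ell$. So $e^{tL}$ satisfies \eqref{Br}.

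The first part of the corollary gives a smooth germ $\zeta$, tangent to the identity, with $\zeta\circ\varphi_t=e^{tL}\zeta$. The map $e^{-sL}\zeta\circ\varphi_s$ is $t$-periodic in $s$. Its average
\[
\frac1t\int_0^te^{-sL}\,\zeta\circ\varphi_s\,ds
\]
is tangent to the identity and conjugates the flow to $e^{sL}$.
\end{proof}

\end{document}
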